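\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stable $p$-Laplace phase transitions]{Stable $p$-Laplace phase
transitions in $\R^3$ and the conjecture of De Giorgi in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire solutions of the equation $\Delta_p u=W'(u)$, where $W$
is a double-well potential and $p\geq 2$. For $p>2$, monotone solutions
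were known to be one-dimensional in dimensions $2$ and $3$, and up to
dimension $8$ under an assumption on their limits.

We prove that every stable solution in $\R^3$ with values in $[-1,1]$ is
one-dimensional. As a consequence, the conjecture of De Giorgi for the
$p$-Laplacian holds in $\R^4$, with no assumption on the limits. The result
in $\R^3$ requires no bound on the energy, and it also covers other
quasilinear operators, such as the mean curvature operator. The proof
separates neighbouring transition layers by means of a convex function of
the gradient, and uses no expansion of their interaction.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the symmetry of entire solutions of
\begin{equation}\label{eq}
\dv\big(a(|\nabla u|)\nabla u\big)=W'(u)\quad\text{in }\R^n,
\end{equation}
where $W$ is a double-well potential. The main example is
\begin{equation}\label{plap}
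\dv\big(|\nabla u|^{p-2}\nabla u\big)=W'(u),\qquad W(u)=(1-u^2)^p ,
\end{equation}
which for $p=2$ is the Allen--Cahn equation. In that case De Giorgi
\cite{DG} conjectured that bounded solutions which are monotone in one
direction depend on a single Euclidean variable if $n\leq8$. For
\eqref{plap} the same statement is known when $n\le3$ \cite{DGa,FSV}.
Valdinoci, Sciunzi, and Savin \cite{VSS} proved it for $n\leq 8$ when $u$
tends to $\pm1$ in the direction of monotonicity.

To remove this last hypothesis in $\R^4$ one has to classify the limits of
$u$, which are stable solutions in $\R^3$. For $p=2$ this was recently
achieved in \cite{CFFFS,L} (see section 2). To our knowledge, both problems
have remained open for every $p\neq 2$. Here we solve them for all $p>2$.

We fix $p\geq2$ and make the following assumptions.
\begin{itemize}
\item[(A)] $a\in C^\infty(0,\infty)$. On every interval $(0,s_0]$, the
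functions $s^{2-p}a(s)$ and $s^{2-p}(sa(s))'$ lie between positive
constants. The matrix $\A(\xi)=D_\xi\big(a(|\xi|)\xi\big)$ extends
continuously to $\xi=0$.
\item[(W)] $W\in C^2([-1,1])\cap C^\infty(-1,1)$ and $W(\pm1)=W'(\pm1)=0$.
The only zero of $W'$ in $(-1,1)$ is $0$, and $W''(0)<0$. Near $\pm1$, the
function $(1-|t|)^{2-p}W''(t)$ lies between positive constants.
\end{itemize}
They hold for \eqref{plap}. With $p=2$, they also hold for the mean
curvature operator, $a(s)=(1+s^2)^{-1/2}$, and $W(u)=(1-u^2)^2$.

\begin{definition}\label{def}
{\rm By a {\it solution} of \eqref{eq} we mean a weak solution
$u\in C^1(\R^n)$ with $|u|\leq1$ and bounded gradient. It is {\it stable}
if
\begin{equation}\label{stable}
Q(\varphi):=\int_{\R^n}\big\{\A(\nabla u)\nabla\varphi\cdot\nabla\varphi
+W''(u)\varphi^2\big\}\,dx\geq0
\end{equation}
for every Lipschitz function $\varphi$ with compact support.}
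\end{definition}

For \eqref{plap}, the bound on the gradient follows from $|u|\le 1$.
In dimension one there is a unique solution $g$ with $g'>0$, $g(0)=0$, and
$g(\pm\infty)=\pm1$. We call $g(e\cdot x+t)$, with $|e|=1$ and $t\in\R$, a
{\it planar layer}. Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm (A)} and {\rm (W)}. Then, every stable solution of \eqref{eq}
in $\R^3$ is either one of the constants $\pm1$ or a planar layer.
\end{theorem}

It leads to the conjecture of De Giorgi for the $p$-Laplacian in dimension
four.

\begin{theorem}\label{mono}
Let $p\geq2$ and let $u$ be a solution of \eqref{plap} in $\R^4$ with
$\partial_{x_4}u>0$. Then, $u$ is a planar layer.
\end{theorem}

We do not treat the range $1<p<2$, where $\A$ is unbounded, nor stable
solutions in dimensions $4\le n\le 7$.

The main tool is a form of the stability inequality in which the weight
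may depend on the direction of the gradient. On the set $\{\nabla u\ne0\}$
we write
$$
\sigma=|\nabla u|,\qquad \nu=\nabla u/\sigma,\qquad m=\sigma^2a(\sigma),
\qquad \langle X,Y\rangle_*=a(\sigma)^{-1}\A(\nabla u) X\cdot Y,
$$
and we set $m=0$ elsewhere. The norm $|\cdot|_*$ is comparable to the
Euclidean one and coincides with it on $\nu^\perp$.

Consider a function $\Theta(x,\xi)$ of $x\in\R^3$ and $\xi\in S^2$, defined
near the graph of $\nu$. We denote by $\Theta_x$ its gradient in $x$, and by
$D$ the covariant derivative in $\xi$. We call $\Theta$ {\it admissible} if
it has compact support in $x$, it is locally a finite sum of terms
$\phi(x)h(N(x),\xi)$ with $\phi,N$ Lipschitz and $h\in C^2$, and the
functions $\Theta,\Theta_x,D\Theta,D\Theta_x,D^2\Theta$ are bounded.

\begin{proposition}\label{key}
Let $u$ be a stable solution and let $\Theta$ be admissible. Then
$\int m\,I(\Theta)\,dx\geq0$, where, summing over repeated indices and
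evaluating at $(x,\nu(x))$,
\begin{align*}
I(\Theta):={}&|\Theta_x|_*^2
+\langle\nabla\nu_i,\,\Theta_xD_i\Theta-\Theta D_i\Theta_x\rangle_*\\
&-\Theta\,(D^2\Theta+\Theta\,{\rm Id})_{ij}
\langle\nabla\nu_i,\nabla\nu_j\rangle_* .
\end{align*}
\end{proposition}

If $\Theta=\eta(x)$, this is the inequality of Sternberg and Zumbrun
\cite{SZ}, in the quasilinear form of \cite{FSV}:
\begin{equation}\label{SZ}
\int\eta^2\,d\mu\leq\int m|\nabla\eta|_*^2\,dx,\qquad\text{where }\
d\mu:=m|\nabla\nu|_*^2\,dx .
\end{equation}

The idea of the proof of Theorem \ref{main} is as follows. Without an
energy bound, $\{u=0\}$ may consist of many sheets lying close to each
other. We would like to move one of them and leave the others fixed, but
the cost of a cut-off between two sheets may be as large as the main terms.
However, adjacent sheets have opposite orientations. Hence we can tell them
apart with a weight which equals $1$ when $\nu$ is near the normal of the
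first sheet, and $0$ when $\nu$ is near the opposite vector. If
$\sigma\Theta$ is a convex function of $\nabla u$, the last term in
$I(\Theta)$ is nonpositive, and it absorbs the error made in this way.

We thus obtain a stability inequality on $\{u=0\}$, with errors which are
exponentially small in the scale at which the sheets are graphs. The
Gauss--Bonnet formula then shows that they are graphs at twice that scale,
and we iterate.

The article is organized as follows. Section 2 describes earlier work and
states the results that we use. Section 3 contains the proof of Proposition
\ref{key} and the construction of the weight. In section 4 we describe $u$
away from the points where $\mu$ concentrates. Section 5 transfers the
stability inequality to the zero set. Theorems \ref{main} and \ref{mono} are
proved in sections 6 and 7.

\section{The conjecture of De Giorgi, stable solutions, and known tools}

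For the Allen--Cahn equation, the conjecture was proved by Ghoussoub and
Gui \cite{GG} for $n=2$, and by Ambrosio and Cabr\'e \cite{AC} for $n=3$.
Savin \cite{S} proved it for $n\leq8$ when the limits are $\pm1$, and del
Pino, Kowalczyk, and Wei \cite{PKW} disproved it for $n\geq9$.

Stable solutions of this equation in $\R^3$ were classified by Chan,
Fern\'andez-Real, Figalli, Florit-Simon, and Serra \cite{CFFFS}, and
independently by Liu, Luo, Wang, J.~Wei, Y.~Wei, and Wu \cite{L}. The
classification up to dimension $7$ has been announced in \cite{O}, and an
anisotropic equation is studied in \cite{CLL}. Both \cite{CFFFS} and
\cite{L} rest on the second order estimates of Wang and Wei \cite{WW}, which
describe the interaction of layers by a Toda system. We know of no such
estimates for the $p$-Laplacian, which degenerates precisely between two
layers.

From these works we take the global strategy, introduced in \cite{CFFS} for
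a free boundary problem. One isolates a bounded cluster of points where the
curvature concentrates. Then one bounds the area of the sheets leaving it by
the method of Pogorelov \cite{P}, and concludes with a logarithmic cut-off.
We isolate the cluster as in \cite{L}, through a sublinear bound for the
curvature. Convex functions of derivatives have been used as test functions
before, for instance in \cite{JS}. What is new here is the direction-dependent
weight, together with the iteration that replaces \cite{WW}.

We now state the results that we need. Since $\nabla u$ is bounded, we may
modify $a$ for large $s$ so that the bounds in (A) hold on $(0,\infty)$. By
\cite{DB,T}, $\nabla u$ is uniformly H\"older continuous. On the open set
$\{\nabla u\neq0\}$ we have $|u|<1$, the solution is smooth, and each
directional derivative $u_e$ satisfies
\begin{equation}\label{lin}
\dv\big(\A(\nabla u)\nabla u_e\big)=W''(u)u_e .
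\end{equation}

Modica's gradient bound \cite{M} was extended to \eqref{eq} by Caffarelli,
Garofalo, and Seg\`ala.

\begin{theorem}[\cite{CGS}]\label{modica}
Every solution of \eqref{eq} satisfies
$$\sigma^2a(\sigma)-\int_0^\sigma sa(s)\,ds\leq W(u)\quad\text{in }\R^n.$$
\end{theorem}

Hence $\sigma\leq C(1-|u|)$. By (A), (W), and $p\geq 2$, there is $\tau_0>0$
such that
\begin{equation}\label{coer}
W''(u)\geq c\,a(\sigma)\quad\text{in }\{|u|\geq1-\tau_0\}\cap\{\sigma>0\}.
\end{equation}

The next statement is the integrated form of the Fiala--Hartman inequality;
see \cite{H} and Chapter 4 of \cite{SST}.

\begin{theorem}[\cite{H,SST}]\label{hart}
Let $M$ be a smooth surface with Gauss curvature $K$. Let $d$ be the
distance either to a point, or to the boundary $\partial M$, assumed to
consist of $k$ smooth closed curves. If $\{d\leq r_1\}$ is compact, then for
a.e. $s\in(0,r_1)$
$$
{\rm length}\{d=s\}\leq \ell_0+k_0s-\int_{\{d<s\}}(s-d)K .
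$$
Here $(\ell_0,k_0)=(0,2\pi)$ in the first case. In the second one,
$\ell_0={\rm length}(\partial M)$ and $k_0=2\pi k+\int_{\partial M}|k_g|$.
\end{theorem}

Finally, we need the classification of minimizers.

\begin{theorem}[\cite{VSS}]\label{vss}
Let $n\leq7$ and $W(u)=(1-u^2)^p$. Assume that $u:\R^n\to(-1,1)$ minimizes
$\int\{|\nabla u|^p/p+W(u)\}$ with respect to compactly supported
perturbations. Then, its level sets are hyperplanes.
\end{theorem}

In sections 3 to 6, $u$ is a stable solution in $\R^3$. The letters $c,C$
denote positive constants depending only on $a$, $W$, and $\sup\sigma$.

\section{Stability and convex functions of the gradient}

\begin{proof}[Proof of Proposition $\ref{key}$]
Let $\chi_\varepsilon=\chi(\sigma/\varepsilon)$, where $\chi$ is smooth and
nondecreasing, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. Test the
equation \eqref{lin} for $u_i$ with $\chi_\varepsilon u_i\eta^2$ and sum over
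$i$. The term containing $\chi'$ is nonnegative. Letting $\varepsilon\to0$,
we find that $a(\sigma)|D^2u|^2\mathbf 1_{\{\sigma>0\}}$ is locally
integrable.

Set $\Psi(x,\xi)=|\xi|\Theta(x,\xi/|\xi|)$ and $\psi=\Psi(x,\nabla u)$.
Subscripts $i,j$ on $\Psi$ denote derivatives in $\xi$. Test \eqref{lin} with
$\chi_\varepsilon^2\psi\Psi_i$, sum over $i$, and subtract the result from
$Q(\chi_\varepsilon\psi)\geq0$. The terms with $W''$ cancel, since
$u_i\Psi_i=\psi$. The terms with $\nabla\chi_\varepsilon$ are bounded by
$$
C_\Theta\int_{\{\varepsilon<\sigma<2\varepsilon\}}
a(\sigma)(|D^2u|^2+\sigma^2)
$$
over a fixed compact set, and thus they tend to zero. Since
$\nabla\psi=\Psi_i\nabla u_i+\Psi_x$, we obtain
$$
0\leq\int_{\{\sigma>0\}}\A\Psi_x\cdot\Psi_x
+\A\nabla u_i\cdot(\Psi_i\Psi_x-\Psi\Psi_{ix})
-\Psi\Psi_{ij}\,\A\nabla u_i\cdot\nabla u_j .
$$
Now we substitute $\Psi_x=\sigma\Theta_x$, $\Psi_i=\Theta\nu_i+D_i\Theta$, and
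$\nabla u_i=\nu_i\nabla\sigma+\sigma\nabla\nu_i$. We also use that
$\sigma(\Psi_{ij})$ equals $D^2\Theta+\Theta\,{\rm Id}$ on $\nu^\perp$ and
annihilates $\nu$. The terms with $\nabla\sigma$ disappear, and the integrand
becomes $mI(\Theta)$.
\end{proof}

Next we construct the weight. Let $\theta_1=3\pi/4$. For a small fixed
$\theta_0\in(0,\pi/8)$, choose a smooth function $\rho>0$ on $[0,\theta_1)$
such that $\rho=1$ on $[0,\theta_0]$, $\rho(\theta)=\theta_1-\theta$ near
$\theta_1$, and
$$
\int_0^{\theta_1}\rho(\phi)\cos\phi\,d\phi=0,\qquad
\int_0^{\theta_1}\rho(\phi)\sin\phi\,d\phi=1 .
$$
For this, start from a function with the required behaviour at the endpoints
and with small integral, and add positive multiples of two bumps placed near
$\pi/3$ and $2\pi/3$. Define
$$
b(\theta)=\int_\theta^{\theta_1}\sin(\phi-\theta)\rho(\phi)\,d\phi
\ \text{ for }\theta\leq\theta_1,\qquad b(\theta)=0\ \text{ for }
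\theta\geq\theta_1 .
$$
Then $b\in C^2$, $b\geq0$, $b''+b=\rho$ on $[0,\theta_1)$, and $b=1$ on
$[0,\theta_0]$. For $N,\xi\in S^2$ forming an angle $\theta$, we put
$b_N(\xi)=b(\theta)$.

\begin{lemma}\label{weight}
Let $\eta_\pm\geq0$ and $N_\pm\in S^2$ be Lipschitz functions of $x$, and let
\begin{equation}\label{two}
\Theta=\min\{\eta_+,\eta_-\}+(\eta_+-\eta_-)^+\,b_{N_+}(\xi)
+(\eta_--\eta_+)^+\,b_{N_-}(\xi).
\end{equation}
Then $D^2\Theta+\Theta\,{\rm Id}\geq0$ and, almost everywhere,
$$
I(\Theta)\leq C\sum_\pm\big(|\nabla\eta_\pm|^2+\eta_\pm^2|\nabla N_\pm|^2\big).
$$
\end{lemma}

\begin{proof}
Let $H=D^2b_N+b_N{\rm Id}$. For $0<\theta<\theta_1$, its eigenvalues along
meridians and along parallels are, respectively,
$$
\rho(\theta)\qquad\text{and}\qquad
b+b'\cot\theta=\frac1{\sin\theta}\int_0^\theta\rho(\phi)\cos\phi\,d\phi .
$$
Both are positive. As $t=\theta_1-\theta\to0^+$, they are comparable to $t$
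and $t^2$, while $b,|b'|,|b''|$ are comparable to $t^3,t^2,t$.

Let $\zeta$ be a tangent vector, with component $\zeta_1$ along the meridian.
We have $|Db_N\cdot\zeta|=|b'||\zeta_1|$ and
$|\partial_NDb_N\cdot\zeta|\leq C|b''||\zeta_1|+C|b'||\zeta|$. Therefore
\begin{equation}\label{dom}
|Db_N\cdot\zeta|^2\leq Cb_NH(\zeta,\zeta),\qquad
|\partial_NDb_N\cdot\zeta|^2\leq CH(\zeta,\zeta).
\end{equation}

By symmetry, we may work on the set $\{\eta_+\geq\eta_-\}$. There
$\Theta=\eta_-+(\eta_+-\eta_-)b_N$ with $N=N_+$. Hence
$c\eta_+b_N\leq\Theta\leq C\eta_+$ and
$$
D^2\Theta+\Theta\,{\rm Id}=\eta_-{\rm Id}+(\eta_+-\eta_-)H\geq c\,\eta_+H .
$$
Thus the last term of $I(\Theta)$ is at most $-cJ$, where
$J=\Theta\eta_+\sum_kH(\partial_k\nu,\partial_k\nu)$. Let
$P=|\nabla\eta_+|+|\nabla\eta_-|+\eta_+|\nabla N|$, so that
$|\Theta_x|\leq CP$. By \eqref{dom} and the two bounds on $\Theta$,
$$
|D_i\Theta\,\nabla\nu_i|\leq CJ^{1/2},\qquad
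\Theta\,|\langle\nabla\nu_i,D_i\Theta_x\rangle_*|\leq CJ^{1/2}P .
$$
We conclude that $I(\Theta)\leq CP^2+CJ^{1/2}P-cJ\leq CP^2$.
\end{proof}

\section{The solution away from the concentration of curvature}

We begin with a rigidity lemma.

\begin{lemma}\label{rigid}
If $\nu$ is constant in a nonempty open subset of $\{\sigma>0\}$, then $u$ is
a planar layer.
\end{lemma}

\begin{proof}
Locally, and after a rotation, $u=v(x_3)$ with $v'>0$ and
$(v'a(v'))'=W'(v)$. Continue $v$ to the maximal interval $J$ where $v'>0$ and
$|v|<1$. The equation is nondegenerate near every point where
$\nabla u\neq0$. Hence unique continuation gives $u=v(x_3)$ in
$\R^2\times J$. At both ends of $J$, $v$ has a limit and $v'\to0$. At an
infinite end, the limit is a zero of $W'$.

We claim that this is also true at a finite end $t_1$. Take
$0\not\equiv\eta\in C^\infty_c(\R^2)$, and take $\phi\in C_c^\infty(\R)$
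supported near $t_1$ with $\phi(t_1)=1$. Consider
$$
\varphi_1=(v'-\varepsilon)^+\mathbf 1_J(x_3)\,\eta(x'/R),\qquad
\varphi_2=\phi(x_3)\,\eta(x'/R).
$$
By \eqref{lin}, $Q(\varphi_1)\leq C'(1+\varepsilon R^2)$. Since $\A$ is
bounded, $Q(\varphi_2)\leq C'R^2$ for $R\ge1$. Here $C'$ is independent of
$\varepsilon$ and $R$. As $\varepsilon\to0$, the bilinear form
$Q(\varphi_1,\varphi_2)$ tends to
$$
R^2\int\eta^2\int_J\big(W'(v)\phi\big)'+O(1)
=\pm R^2\,W'(v(t_1))\int\eta^2+O(1).
$$
Since $Q\geq0$, the Cauchy--Schwarz inequality and $R\to\infty$ give
$W'(v(t_1))=0$.

By the first integral of the ODE, the two limits of $v$ have the same value
of $W$. Hence they are $-1$ and $1$, the function $v$ is a translate of $g$,
and $J=\R$.
\end{proof}

\begin{lemma}\label{compact}
Given $\varepsilon,\ell>0$, there exist $L,\gamma>0$ with the following
property. If $\mu(B_L(x))\leq\gamma$, then $u$ is $\varepsilon$-close in
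$C^1(B_\ell(x))$ to $1$, to $-1$, or to a planar layer. Moreover,
\begin{equation}\label{sublin}
\mu(B_R)=o(R)\quad\text{as }R\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\mu(B_j(x_j))\to0$. A subsequence of $u(\cdot+x_j)$ converges
in $C^1_{\rm loc}$ to a solution $u_\infty$, and smoothly where
$\nabla u_\infty\neq0$. The limit is stable, since $\A$ and $W''$ are
continuous. By Fatou's lemma, its normal is locally constant. By Lemma
\ref{rigid}, $u_\infty$ is a planar layer or a constant. The constant $0$ is
unstable because $W''(0)<0$. This proves the first statement.

By \eqref{SZ}, $\mu(B_R)\leq CR^{-2}\int_{B_{2R}}m\leq CR$. Fix $\ell\geq1$
and apply the first statement with $\varepsilon=1/\ell$. The points of $B_R$
with $\mu(B_L(x))>\gamma$ are covered by $O(R)$ balls of radius $2L$. At all
other points, $\int_{B_\ell(x)}m\leq C\ell^2$. Hence
$\limsup R^{-3}\int_{B_R}m\leq C/\ell$. As $\ell$ is arbitrary,
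$\int_{B_R}m=o(R^3)$, and \eqref{sublin} follows.
\end{proof}

We now fix a small $\delta\in(0,\tau_0)$, and then a large number $T_0$
depending on $\delta$. Constants denoted by $C_\delta$ may depend on
$\delta$, but not on $T_0$. We write
$$
\Sigma=\{u=0\},\qquad \cC=\{|u|\leq1-\delta\},
$$
and we call $\cC$ the {\it core}. For $|t|<1$, let $w(t)$ be the value of
$g'a(g')$ at the point where $g=t$. The number
$\kappa=\int_{|t|\leq1-\delta}w(t)\,dt$ satisfies $c\leq\kappa\leq C$.

Next we choose $L$ and $\gamma$ in Lemma \ref{compact}, with $\varepsilon$
small and $\ell$ large in terms of $\delta$ and $T_0$. Let
$$
\cB=\{x:\mu(B_L(x))>\gamma\}.
$$
A set is {\it clean} if it does not meet $\cB$. Near a point of
$\cC\setminus\cB$, interior estimates improve the approximation by a planar
layer to the $C^2$ norm. Therefore the following facts hold outside $\cB$.
\begin{itemize}
\item[(G1)] $\Sigma$ is a smooth embedded surface, and
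$|\nabla\nu|\leq\delta^2/T_0$ in $\cC$.
\item[(G2)] $\cC$ is a tubular neighbourhood of $\Sigma$, of width at most
$C_\delta$, with nearest point projection $\pi$. In $\cC$ we have
$|\nu-\nu\circ\pi|\leq\delta$ and $\sigma a(\sigma)=(1+O(\delta))w(u)$. The
projection by $\pi$ of the measure $m\,dx$ on $\cC$ has density
$(1+O(\delta))\kappa$. The set $\{|u|\leq1-\tau_0\}$ lies within distance $C$
of $\Sigma$.
\item[(G3)] For $y\in\Sigma$, $|\nabla\nu(y)|^2\leq C\mu(B_c(y))$ and
$B_c(y)\subset\cC$.
\end{itemize}
Property (G3) is the interior gradient estimate for the quotients
$q=u_i/u_e$, where $e=\nu(y)$. Indeed, near $y$ they solve the uniformly
elliptic equation $\dv(u_e^2\A\nabla q)=0$, whose coefficients are smooth
with uniform bounds.

We denote by $\II$ and $K$ the second fundamental form and the Gauss
curvature of the level sets. Recall that
$-2K\leq|\II|^2\leq|\nabla\nu|_*^2$.

Outside the core we use the following consequence of Theorem \ref{modica}.

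\begin{lemma}\label{decay}
Let $r\geq2$, let $U\subset B_r(x_0)$ be open, and let $\psi=(u_e)^+$ with
$|e|=1$. Assume that $\psi$ vanishes in $U\cap\{|u|\leq1-\tau_0\}$ and near
$\partial U\cap B_r(x_0)$. Then
$$\int_{U\cap B_1(x_0)}a(\sigma)\psi^2\leq Ce^{-cr}.$$
\end{lemma}

\begin{proof}
Let $\varphi$ be Lipschitz and supported in $B_r(x_0)$. Test \eqref{lin} with
$(u_e-\varepsilon)^+\varphi^2\mathbf 1_U$ and let $\varepsilon\to0$. By
\eqref{coer},
$$\int_Ua\psi^2\varphi^2\leq C\int_Ua\psi^2|\nabla\varphi|^2 .$$
Take $\varphi=\zeta e^{-c|x-x_0|}$, where $\zeta$ is a cut-off equal to $1$
in $B_{r-1}(x_0)$. For $c$ small, the derivative of the exponential is
absorbed by the left hand side.
\end{proof}

Suppose that $B_r(x)$ is clean and does not meet $\Sigma$. The lemma, (G2),
and the H\"older continuity of $\nabla u$ give $m(x)\leq Ce^{-cr}$. Outside
$\cC$ we also have $m\leq C\delta^p\leq C\delta^2$, by Theorem \ref{modica}.
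Taking the geometric mean, we obtain
\begin{equation}\label{tail}
m(x)\leq C\delta e^{-cr}\qquad\text{if moreover }x\notin\cC .
\end{equation}

\begin{definition}\label{reg}
{\rm Let $T\geq T_0$. A point $x$ is {\it $T$-regular} if $B_{2T/\delta}(x)$
is clean and, for every $y\in\Sigma\cap B_{10T}(x)$, we have
$|\nu-\nu(y)|\leq\delta$ in the intrinsic ball of $\Sigma$ with center $y$
and radius $T/\delta$.}
\end{definition}

A $T$-regular point is $T'$-regular for $T_0\leq T'\leq T$. By (G1), $x$ is
$T_0$-regular as soon as $B_{2T_0/\delta}(x)$ is clean.

Let $x$ be $T$-regular. Each $y\in\Sigma\cap B_{10T}(x)$ lies on a graph
contained in $\Sigma$, of slope at most $2\delta$, over a disk of radius
$T/(2\delta)$. These graphs do not cross, and hence their normals agree, up
to sign, with an error $C\delta$. Thus, in suitable coordinates,
$\Sigma\cap B_{10T}(x)$ is covered by finitely many ordered graphs of slope
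at most $C\delta$ over a common disk of radius $100T$. We call them
{\it sheets}. Since $u$ changes sign across each of them, consecutive sheets
have opposite orientations. If $x\notin\Sigma$, the sheets immediately above
and below $x$, when they exist, are said to be {\it adjacent} to $x$.

\section{A stability inequality on the zero set}

Let $\chi_0,\chi_1:\R^3\to[0,1]$ be $1$-Lipschitz functions with compact
support, such that $\chi_1=1$ near $\supp\chi_0$. We allow $\chi_0\equiv0$.
Let $\cO$ be the closure of $\{\chi_0<1,\ \chi_1>0\}$. Let $T=T(x)\geq T_0$
be a $\delta$-Lipschitz function, and assume that every $x\in\cO$ is
$T(x)$-regular. Define
$$
\Omega=\bigcup_{x\in\cO}B_{20T(x)}(x),\qquad
\Sigma^*=\Sigma\cap\bigcup_{x\in\cO}B_{10T(x)}(x),
$$
and let $\cC^*$ be the part of the core lying over $\Sigma^*$.

Consider locally Lipschitz functions $F:\Sigma^*\to[0,1]$ and
$\omega:\Sigma^*\to(0,\infty)$, and a number $\beta\in[0,1]$, such that
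\begin{equation}\label{slow}
\left\{\begin{array}{l}
|\nabla F|\leq\omega F,\quad |\nabla\omega|\leq\delta\omega/T,\quad
\omega\leq\delta/T,\\
F=1\ \text{ within distance $20T$ of }\supp\chi_0,\\
F\leq\beta\ \text{ within distance $20T$ of }\{\chi_1<1\}.
\end{array}\right.
\end{equation}
We introduce the quantities
$$
X=\int_{\Sigma^*}\omega^2F^2,\qquad
Y=\mu(\{\chi_0=1\})+\int_{\cC^*\cap\{\chi_0<1\}}(F\circ\pi)^2\,d\mu,
$$
$$
\cE=\int_{\cO}e^{-cT}dx+\beta^2|\Omega|,\qquad
V=\big|\{x\in\Omega:\dist(x,\supp\chi_0)\leq20T\}\big| .
$$

\begin{proposition}\label{surface}
Under these assumptions, and for $c$ small in the definition of $\cE$,
\begin{align}
Y&\leq CX+C_\delta\cE,\label{ineq1}\\
-\int_{\Sigma^*}KF^2&\leq X+C_\delta(V+\cE).\label{ineq2}
\end{align}
\end{proposition}

\begin{proof}
{\it Step 1. Averages on a sheet.} Fix a smooth function $k\geq0$ with $k=1$
on $[0,5/2]$ and $k=0$ on $[3,\infty)$. Let $x\in\cO$ and let $\Gamma$ be a
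sheet with $\dist(x,\Gamma)\leq2T(x)$. Denote by $F_\Gamma(x)$ and
$\nu_\Gamma(x)$ the averages of $F$ and $\nu$ over $y\in\Gamma$ with weight
$k(|x-y|/T(x))$, and let $N_\Gamma=\nu_\Gamma/|\nu_\Gamma|$.

By \eqref{slow}, $F$ and $\omega$ vary by a factor $1+O(\delta)$ on
$\Gamma\cap B_{5T}(x)$. The normalized kernel has gradient $O(T^{-3})$ in $x$,
and this gradient has integral zero in $y$. Hence the Poincar\'e inequality
on a disk gives
\begin{equation}\label{avg}
|\nabla F_\Gamma|^2+F_\Gamma^2|\nabla N_\Gamma|^2\leq
\frac C{T^2}\int_{\Gamma\cap B_{5T}(x)}(\omega^2+|\II|^2)F^2 .
\end{equation}

Suppose now that $x\in\cC$ and that $\Gamma$ is the nearest sheet. We may
assume that $\dist(x,\Gamma)\leq\delta T$, since $T_0$ is large. In graph
coordinates, the gradient of the normalized kernel then differs by
$O(\delta T^{-3})$ from that of a convolution kernel in the horizontal
variables, of fixed width. Thus $\nabla F_\Gamma$ is an average of the
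horizontal gradient of $F$, up to an error $O(\delta)\omega F$. Since $\nu$
is vertical up to $O(\delta)$, we get
\begin{equation}\label{avgcore}
F_\Gamma=(1+O(\delta))F\circ\pi,\qquad
|\nabla F_\Gamma|_*\leq(1+C\delta)(\omega F)\circ\pi\qquad\text{in }\cC .
\end{equation}

\smallskip
{\it Step 2. The test function.} Let $\zeta$ be a smooth cut-off equal to $1$
on $[0,1]$ and to $0$ on $[3/2,\infty)$. For $x\in\cO\setminus\Sigma$, let
$\Gamma_\pm$ be the adjacent sheets and put
$$
\eta_\pm=\zeta\big(\dist(x,\Gamma_\pm)/T\big)F_{\Gamma_\pm},\qquad
N_\pm=N_{\Gamma_\pm}.
$$
If $\Gamma_\pm$ is absent or farther than $2T$, we set $\eta_\pm=0$; then
$N_\pm$ plays no role. Let $\Theta'$ be given by \eqref{two}, and define
$$
\Theta=\chi_1\big(\chi_0+(1-\chi_0)\Theta'\big).
$$

When both vectors are defined, $|N_++N_-|\leq C\delta$. Consequently, if
$\xi$ forms an angle less than $\theta_0$ with $N_+$, then $b_{N_+}(\xi)=1$
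and $b_{N_-}(\xi)=0$, so that $\Theta'=\eta_+$. The same holds with the signs
exchanged. In particular, for $x\in\cC$ and $\xi$ near $\nu(x)$ we have
$\Theta'=F_\Gamma(x)$, where $\Gamma$ is the nearest sheet. Hence $\Theta$
extends across $\Sigma$, and it is admissible. By Lemma \ref{weight}, the
last term of $I(\Theta)$ is nonpositive everywhere.

\smallskip
{\it Step 3. A negligible set.} Let $S$ be the set of $x\in\cO$ with
$\sigma(x)>0$ for which one of the following holds:
\begin{itemize}
\item[(i)] $\dist(x,\Sigma)\geq T/4$;
\item[(ii)] the nearest sheet $\Gamma$ is at distance less than $T/4$, the
angle between $\nu(x)$ and $N_\Gamma(x)$ is at least $\theta_0/2$, and the
other adjacent sheet is absent or at distance at least $T$.
\end{itemize}
Note that $S$ does not meet the core. We claim that
\begin{equation}\label{negl}
\int_{S\cap B_1(x)}m\leq Ce^{-cT(x)}\qquad\text{for all }x\in\cO .
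\end{equation}

For points of type (i) this is \eqref{tail}. Let $x_0$ be of type (ii), with
$\Gamma$ oriented by $e_3$. Choose a fixed finite set of unit vectors $e$
with $e\cdot e_3\leq-c$, such that every unit vector $\xi$ forming an angle
at least $\theta_0/4$ with $e_3$ satisfies $e\cdot\xi\geq c$ for one of them.
For each such $e$, the function $(u_e)^+$ vanishes in the part of the core
around $\Gamma$. Let $U$ be the part of $B_{T/4}(x_0)$ on the same side of
$\Gamma$ as $x_0$. It meets no other part of the core, and so Lemma
\ref{decay} applies. Since $m\leq C\sum_ea(\sigma)((u_e)^+)^2$ at the points
of type (ii) near $x_0$, the claim follows.

On $S$ we use the crude bound $I(\Theta)\leq C(1+|\nabla\nu|)$. By
\eqref{SZ}, $\mu(B_1(x))\leq C$ for all $x$. Thus \eqref{negl} and the
Cauchy--Schwarz inequality give $\int_SmI(\Theta)\leq C\cE$. Similarly,
$I(\Theta)\leq C\beta^2(1+|\nabla\nu|)$ in $\{\chi_1<1\}$, and this region
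contributes at most $C\cE$.

\smallskip
{\it Step 4. Proof of \eqref{ineq1}.} It remains to consider the points with
$\chi_1=1$ which are not in $S$. If such a point lies in $\cO$, one of two
things happens. Either $\Theta'=F_\Gamma$ for $\xi$ near $\nu$, where
$\Gamma$ is the nearest sheet, or $\eta_\pm=F_{\Gamma_\pm}$ for both signs.
In both cases $\Theta'=1$ where $\chi_0>0$, by \eqref{slow}. Hence
$\Theta=\Theta'$ at these points of $\cO$, while $\Theta=1$ in
$\{\chi_0=1\}$.

In the core and in $\{\chi_0=1\}$ we have
$I(\Theta)=|\Theta_x|_*^2-\Theta^2|\nabla\nu|_*^2$. By \eqref{avgcore} and
(G2), their total contribution is at most
$$(1+C\delta)\kappa X-(1-C\delta)Y+C_\delta\cE .$$

At the remaining points, Lemma \ref{weight} bounds $I(\Theta)$ by a constant
times the sum of the right hand sides of \eqref{avg}, over the adjacent
sheets within distance $T$. Consider a vertical segment of length at most
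$6T$ which starts on a sheet and crosses no other one. By \eqref{tail}, the
integral of $m$ over its part outside the core is at most $C\delta$. By
Fubini's theorem, these points contribute at most
$C\delta\int_{\Sigma^*}(\omega^2+|\II|^2)F^2$. Moreover, (G3) gives
\begin{equation}\label{IIY}
\int_{\Sigma^*}|\II|^2F^2\leq CY+C_\delta\cE .
\end{equation}
Adding all contributions, Proposition \ref{key} leads to
\begin{equation}\label{sharp}
Y\leq(1+C\delta)\kappa X+C_\delta\cE ,
\end{equation}
which implies \eqref{ineq1}.

\smallskip
{\it Step 5. Proof of \eqref{ineq2}.} In the core, let
$f=(1-\chi_0)\chi_1F_\Gamma^2$, where $\Gamma$ is the nearest sheet. By the
coarea formula and (G2),
$$
(1+C\delta)Y+C_\delta\cE\geq\int_{\cC}f\,d\mu\geq
(1-C\delta)\int_{|t|\leq1-\delta}w(t)\int_{\{u=t\}}(-2K)f\;dt .
$$
The pull-back by $\nu$ of the area form of $S^2$ is a closed $2$-form. Its
restriction to each level set is $K$ times the area form. Thus, by Stokes'
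theorem and (G1),
$$
\Big|\int_{\{u=t\}}Kf-\int_\Sigma Kf\Big|\leq
C\int_{\cC}|\nabla f||\nabla\nu|^2\leq
\frac{C_\delta}{T_0}\,Y+C_\delta(V+\cE).
$$
We take $T_0$ so large that $C_\delta/T_0\leq\delta$ here. By \eqref{avgcore}
and \eqref{IIY}, replacing $\int_\Sigma Kf$ by $\int_{\Sigma^*}KF^2$ produces
an error of at most $C\delta Y+C_\delta(V+\cE)$. Together with \eqref{sharp},
this gives
$$
-2\int_{\Sigma^*}KF^2\leq(1+C\delta)X+C_\delta(V+\cE).
$$
For $\delta$ small we obtain \eqref{ineq2}.
\end{proof}

\section{Symmetry of stable solutions in dimension $n=3$}

We apply Proposition \ref{surface} in two configurations. In both of them
$R$ is a large parameter.

\smallskip
{\it Configuration {\rm I}.} Here $y_0\in\Sigma$, $T=\log^2R$, and all points
of $B_{3R^2}(y_0)$ are $T$-regular. We take $\chi_0\equiv0$, and $\chi_1$
equal to $1$ in $B_{R^2}(y_0)$ and to $0$ outside $B_{R^2+1}(y_0)$. We let $d$
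be the intrinsic distance to $y_0$ in $M=\Sigma\cap B_{3R^2}(y_0)$, and we
put $n_0=1$.

\smallskip
{\it Configuration {\rm II}.} Here $Z$ is a nonempty bounded subset of $\cB$
with $\dist(Z,\cB\setminus Z)\geq10R^2$. We let $\varrho=\dist(\cdot,Z)$, and
$n_0$ is the number of points in a maximal $2L$-separated subset of $Z$.
Then
\begin{equation}\label{count}
\mu(\{\varrho\leq L\})\geq\gamma n_0,\qquad
|\{\varrho\leq r\}|\leq Cn_0r^3\ \text{ for }r\geq2L .
\end{equation}
We are given large numbers $D\geq2L$ and $R\gg D$. We assume that the points
with $D\leq\varrho\leq R^2+1$ are $T$-regular for $T=c_1\log^2\varrho$, where
$c_1$ is a fixed positive constant. We take $\chi_0$ equal to $1$ in
$\{\varrho\leq D\}$ and to $0$ in $\{\varrho\geq D+1\}$. We take $\chi_1$
equal to $1$ in $\{\varrho\leq R^2\}$ and to $0$ in $\{\varrho\geq R^2+1\}$.

Let $\tilde\varrho$ be a mollification of $\varrho$ at unit scale. Apply
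Sard's theorem and the coarea formula to $\tilde\varrho|_\Sigma$, and use
\eqref{count}. We find a regular value $s_0\in[2D,3D]$ such that the curves
$\Sigma\cap\{\tilde\varrho=s_0\}$ have length and total curvature in $\R^3$
at most $CD^3n_0$. By Fenchel's theorem, their number satisfies the same
bound. Let $M=\Sigma\cap\{\tilde\varrho\geq s_0,\ \varrho<3R^2\}$, and let $d$
be the intrinsic distance in $M$ to these curves. We set $d=0$ on
$\Sigma\cap\{\tilde\varrho<s_0\}$.

\smallskip
In both configurations, $d$ may be $+\infty$ on some components, and there
the functions $F$ below vanish. We denote by $C_1$ constants depending on
$\delta$ and, in Configuration II, on $D$. They do not depend on $R$ or $Z$.

\begin{lemma}\label{log}
Let $R$ be large, and let $Y$ correspond to
$$
F=\big(1+d/\sqrt R\,\big)^{-\varepsilon}e^{-d/R},\qquad
\varepsilon=(\log R)^{-1/2}.
$$
Then $Y\leq C_1\varepsilon$ in Configuration {\rm I}, and
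$Y\leq n_0(C_1\varepsilon+\epsilon_D)$ in Configuration {\rm II}. Here
$\epsilon_D\to0$ as $D\to\infty$, independently of $R$ and $Z$.
\end{lemma}

\begin{proof}
All the functions $F$ in this proof satisfy $F\leq e^{-d/R}$. Since $d$
dominates the Euclidean distance, we may take $\beta=e^{-R/2}$. We have
$|\Omega|\leq Cn_0R^6$ and $V\leq C_1n_0$. In Configuration I,
$$\cE\leq CR^6\big(e^{-c\log^2R}+e^{-R}\big)\leq1/R .$$
In Configuration II, \eqref{count} gives
$$
\cE\leq Cn_0\int_{D/2}^\infty r^2e^{-cc_1\log^2r}\,dr+n_0/R ,
$$
and the integral tends to zero as $D\to\infty$.

We first show that
\begin{equation}\label{area}
\int_{\Sigma^*}e^{-2d/r}\leq C_1n_0r^2\qquad\text{for }\sqrt R\leq r\leq R .
\end{equation}
The functions $e^{-d/r}$ and $\omega=1/r$ satisfy \eqref{slow}. Let
$\phi(s)=e^{-2s/r}$. Multiply the inequality of Theorem \ref{hart} by
$\phi''(s)$ and integrate over $(0,R^2/2)$. The terms coming from the upper
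endpoint, as well as all integrals over $\Sigma^*\cap\{d\geq R^2/2\}$, are at
most $n_0e^{-R/2}$. The part of $\Sigma^*$ where $d=0$ has area at most
$C_1n_0$. Since $|K|\leq1$ and $\ell_0+k_0\leq C_1n_0$, we obtain
$$
\frac4{r^2}\int_{\Sigma^*}e^{-2d/r}\leq C_1n_0-\int_{\Sigma^*}Ke^{-2d/r}.
$$
By \eqref{ineq2}, the right hand side is at most
$C_1n_0+r^{-2}\int_{\Sigma^*}e^{-2d/r}$. This proves \eqref{area}.

Now let $F$ be as in the statement. It satisfies \eqref{slow} with
$\omega=\varepsilon/(\sqrt R+d)+1/R$. We split $\{d\leq R\}$ into the regions
where $\sqrt R+d$ is comparable to $2^j\sqrt R$, and use \eqref{area} in each
of them. In $\{d>R\}$ we use \eqref{area} with $r=R$. This gives
$$
X\leq C_1n_0\Big(\varepsilon^2\sum_{j\geq0}2^{-2\varepsilon j}
+R^{-\varepsilon}\Big)\leq C_1n_0\,\varepsilon .
$$
The lemma follows from \eqref{ineq1}.
\end{proof}

Configuration I improves the scale of regularity.

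\begin{proposition}\label{boot}
If $T_0$ is large enough, there exist $c_1,r_1>0$ with the following
property. If $r\geq r_1$ and $B_r(x)$ is clean, then $x$ is
$(c_1\log^2r)$-regular.
\end{proposition}

\begin{proof}
Let $T\geq T_0$ and $R=e^{\sqrt T}$. Suppose that all points of $B_{4R^2}(x)$
are $T$-regular. We claim that $x$ is $2T$-regular.

Take $y_0\in\Sigma\cap B_{20T}(x)$. By Lemma \ref{log}, $Y\leq C_\delta
T^{-1/4}$. Since $F\geq1/4$ in $\{d\leq\sqrt R\}$, (G3) gives
\begin{equation}\label{small}
\int_{\{d\leq\sqrt R/2\}}|\II|^2+\sup_{\{d\leq\sqrt R/2\}}|\II|^2
\leq C_\delta T^{-1/4}.
\end{equation}
Applying Definition \ref{reg} along a chain of ten balls, we see that
$|\nu-\nu(y_0)|\leq10\delta$ in $\{d<10T/\delta\}$. Hence this set contains a
graph of slope at most $C\delta$ over the disk of radius $9T/\delta$ centered
at $y_0$.

On this graph, the Poincar\'e inequality and \eqref{small} show that the
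averages of $\nu$ over concentric disks of radii $s$ and $2s$ differ by at
most $C_\delta T^{-1/8}$. The same bound holds for the oscillation of $\nu$
on unit disks. Summing over dyadic radii between $1$ and $4T/\delta$, we get
$$
|\nu-\nu(y_0)|\leq C_\delta T^{-1/8}\log T\leq\delta\qquad
\text{in }\{d<2T/\delta\},
$$
provided that $T_0$ is large. This proves the claim.

Let $T_j=2^jT_0$. By induction, $x$ is $T_j$-regular whenever $B_r(x)$ is
clean and
$$r\geq2T_0/\delta+4\sum_{i<j}e^{2\sqrt{T_i}} .$$
The right hand side is at most $e^{2\sqrt{T_j}}$ for large $j$, and the
proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
We first show that $\cB$ is empty. Assume the contrary. Fix $D\geq r_1$ so
large that $\epsilon_D<\gamma/2$, and then $R$ so large that
$C_1(\log R)^{-1/2}<\gamma/2$.

Take a point of $\cB$. Let $Z$ be the set of points of $\cB$ that can be
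joined to it by a finite chain in $\cB$ with steps shorter than $10R^2$. If
$Z$ were unbounded, then for large $r$ the ball $B_r$ would contain at least
$c'r$ disjoint balls of radius $L$ centered in $\cB$, with $c'>0$ independent
of $r$. This would contradict \eqref{sublin}. Hence $Z$ is bounded, and
$\dist(Z,\cB\setminus Z)\geq10R^2$.

If $D\leq\varrho(x)\leq R^2+1$, the ball $B_{\varrho(x)}(x)$ is clean. By
Proposition \ref{boot}, we are in Configuration II. Now \eqref{count} and
Lemma \ref{log} give
$$
\gamma n_0\leq\mu(\{\chi_0=1\})\leq Y<\gamma n_0 ,
$$
a contradiction. Thus $\cB=\emptyset$.

If $\Sigma=\emptyset$, then the core is empty by (G2), and $m\equiv0$ by
\eqref{tail}. Hence $u\equiv\pm1$. Otherwise, take $y_0\in\Sigma$. By
Proposition \ref{boot}, every point is $T$-regular for every $T\ge T_0$.
Thus Configuration I is available for all large $R$. Letting $R\to\infty$ in
Lemma \ref{log}, we find that $\mu$ vanishes near $y_0$. By Lemma
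\ref{rigid}, $u$ is a planar layer.
\end{proof}

\section{Monotone solutions in dimension $n=4$}

The passage from stable to monotone solutions follows the lines of
\cite{AAC,JM}; see also \cite{FV}. We include it for completeness. We write
$E$ for the energy $\int\{|\nabla v|^p/p+W(v)\}$, computed in a ball which
contains the support of the perturbation.

\begin{proof}[Proof of Theorem $\ref{mono}$]
Since $\nabla u\neq0$, the solution is smooth and $|u|<1$. The function
$\partial_{x_4}u$ is a positive solution of \eqref{lin}. Testing this
equation with $\varphi^2/\partial_{x_4}u$, we see that $u$ is stable.

As $t\to\pm\infty$, the translates $u^t=u(\cdot+te_4)$ converge in
$C^1_{\rm loc}$ to solutions $u^\pm$ which do not depend on $x_4$. They are
stable in $\R^4$, because $\A$ and $W''$ are continuous. Using test functions
$\varphi(x')\eta(x_4/R)$ with $R\to\infty$, we find that they are stable in
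$\R^3$. By Theorem \ref{main}, each of them is $\pm1$ or a planar layer.

Next, $u$ minimizes $E$ among the competitors $v$ with $u^-\leq v\leq u^+$.
Indeed, for $u^-(x)<z<u^+(x)$ let $q(x,z)=\nabla u^t(x)$, where $t$ is
determined by $u^t(x)=z$. By \eqref{plap}, the vector field
$$
\big(|q|^{p-2}q,\ (1-1/p)|q|^p-W(z)\big)
$$
is divergence free in $(x,z)$. By Young's inequality, its flux through the
graph of $v$, in the direction $(\nabla v,-1)$, is at most $E(v)$, with
equality for $v=u$. Hence $E(u)\leq E(v)$ whenever $u^{-t}\leq v\leq u^t$ for
some $t>0$. The general case follows by truncating $v$ between $u^{-t}$ and
$u^t$ and letting $t\to\infty$.

The same argument shows that planar layers minimize $E$ among competitors
with values in $[-1,1]$, and this is obvious for the constants $\pm1$. Let
$v$ be any compactly supported perturbation of $u$. After a truncation, we
may assume that $|v|\leq1$. The function $\max\{v,u^+\}$ is a competitor for
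$u^+$, and
$$
E(\min\{v,u^+\})+E(\max\{v,u^+\})=E(v)+E(u^+).
$$
Thus replacing $v$ by $\min\{v,u^+\}$ does not increase the energy. The same
is true if we then take the maximum with $u^-$. We conclude that
$E(u)\leq E(v)$.

By Theorem \ref{vss}, the level sets of $u$ are hyperplanes. They are
parallel, since they are disjoint. Hence $u$ is a bounded and strictly
monotone function of one variable. By the first integral of the ODE, it is a
planar layer.
\end{proof}

\end{document}
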